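\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\newenvironment{remark}{\vskip6pt\noindent{\it Remark:}}{\vskip6pt}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Dir}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\g}{\mathfrak g}
\newcommand{\E}{\mathbf E}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Strong KT threefolds with trivial canonical bundle}
\author{Claude}
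\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the compact complex threefolds with trivial canonical bundle which admit a strong KT (pluriclosed) metric. Those which are not K\"ahler are principal torus bundles over complex tori or Seifert elliptic bundles over K3 orbifolds, and we determine exactly which bundles occur. More generally, a non-K\"ahler strong KT threefold with vanishing first Bott--Chern class is a Seifert torus bundle over a K\"ahler orbifold. The corresponding statement is false in dimension four.
\end{abstract}

\section*{Introduction}

By the Beauville--Bogomolov theorem \cite{Be}, a compact K\"ahler manifold with trivial canonical bundle is finitely covered by a product of a torus, Calabi--Yau manifolds and hyper-K\"ahler manifolds. For surfaces, little changes if the K\"ahler hypothesis is dropped: Kodaira showed that the only further examples are principal elliptic bundles over elliptic curves \cite{Ko}. For threefolds no such description is in sight. There are complex structures with trivial canonical bundle on connected sums of copies of $S^3\times S^3$ \cite{Fr}, and simply connected examples with arbitrarily large $b_2$ \cite{HS}; see \cite{To} for a survey.

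One difference between the two dimensions is that every compact surface has a {\it strong KT} (SKT) metric, that is, a Hermitian metric with $\del\db\omega=0$ \cite{Ga}. This raises the problem of finding all SKT threefolds with trivial canonical bundle, and of deciding whether Kodaira's description extends to them. So far the problem has been treated one family at a time. Invariant structures on nilmanifolds and solvmanifolds were studied in \cite{FPS,FOU} and torus bundles in \cite{GGP}, while Fu, Li and Yau showed that the complex structures on $\#_kS^3\times S^3$ obtained by conifold transitions are not SKT \cite{FLY}. There is also a structure theory for threefolds with a Bismut--Ricci flat SKT metric, where the metric itself supplies a symmetry \cite{ABLS}. The closest general result is the recent work of Ren and Tang \cite{RT}, who characterize by a cohomological condition the SKT threefolds which are K\"ahler.

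In this paper we solve the problem. We prove that if $X$ is a compact SKT threefold which is not K\"ahler and has $c_1^{BC}(X)=0$, then $G=\Aut^0(X)$ is a compact complex torus of dimension one or two and $X/G$ is a K\"ahler orbifold (Theorem \ref{main}). When the canonical bundle is trivial, $X/G$ is an elliptic curve, a complex 2-torus or a K3 orbifold, and one equation on the Chern class decides which bundles are SKT (Theorem \ref{list}). In particular, a simply connected example has $1\le b_2\le20$ and $b_3=2b_2+2$.

A holomorphic vector field is easily obtained from Cavalcanti's Hodge theory for SKT manifolds \cite{Ca}. The difficulty is to show that its flow is relatively compact, since the usual cohomological bound on the volumes of graphs \cite{Fu78,Li} requires a closed metric. If these volumes are unbounded, the rescaled pullbacks of $\omega$ converge to a positive current. We lift the flow to the holomorphic Courant algebroid defined by $\del\omega$, in the spirit of the lifted actions of \cite{BCG}. The $B$-fields of an automorphism and of its inverse then cancel in the limit, which makes the current closed. A second use of Hodge theory, together with an ergodic argument, shows that the flow cannot produce such a current. Both steps rely on the positive currents constructed in \cite{RT}.

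The paper is organized as follows. In Section \ref{sec:form} we collect the facts we need about the intersection form of an SKT threefold. In Section \ref{sec:hodge} we produce holomorphic vector fields, and in Section \ref{sec:flows} we estimate their flows. Section \ref{sec:pairing} shows that these fields detect the failure of the K\"ahler condition. We prove that $G$ is compact in Section \ref{sec:compact} and deduce the classification in Section \ref{sec:class}. Section \ref{sec:examples} contains examples, among them a counterexample in dimension four.

\section{The intersection form of an SKT threefold}\label{sec:form}

Until the end of Section \ref{sec:compact}, $X$ is a compact connected complex threefold with an SKT metric $\omega$, with no K\"ahler metric, and with $c_1^{BC}(X)=0$.

By a {\it flat bundle} we mean a flat Hermitian line bundle. Its holomorphic sections are parallel, by the maximum principle. The last hypothesis says that the canonical bundle $K$ is flat. Let $\Phi$ be the tautological $K^{-1}$-valued $(3,0)$-form, and scale the metric on $K$ so that $\mu=i\Phi\wedge\bar\Phi$ has total mass one. This determines $\mu$, so every automorphism of $X$ preserves it.

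Let $S=e^f\omega^2$ satisfy $\del\db S=0$ \cite{Ga}. We write $\deg P=\int P\wedge S$ for a $(1,1)$-form or current $P$. For closed $(1,1)$-forms with values in a flat bundle, put
$$Q(P,P')=\int P\wedge\bar P'\wedge\omega .$$
This depends only on their Bott--Chern classes. The next lemma is standard, at least for trivial coefficients \cite{JY,CR,RT}.

\begin{lem}\label{index}
Let $V$ be a flat bundle.
\begin{enumerate}
\item[(a)] If $\xi\in\Omega^{1,0}(V)$ and $\del\db\xi=0$, then $Q(\db\xi,\db\xi)=\int\del\xi\wedge\overline{\del\xi}\wedge\omega\ge0$.
\item[(b)] Holomorphic 1-forms and 2-forms with values in $V$ are closed.
\item[(c)] Let $P\in\Omega^{1,1}(V)$ be closed. If $V$ is nontrivial or $\deg P=0$, then $Q(P,P)\le0$, with equality only if $P$ is $\del\db$-exact.
\item[(d)] Let $\xi$ be as in (a). If $V$ is nontrivial or $\deg\db\xi=0$, then $\xi=w+\del f$ with $w$ holomorphic. In particular $\del\xi=0$.
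\item[(e)] Let $w\ne0$ be a holomorphic $V$-valued 1-form and $R_w=iw\wedge\bar w$. If $P\in\Omega^{1,1}$ is closed, $Q(P,R_w)=0$ and $Q(P,P)\ge0$, then $P=cR_w+\del\db f$ for a constant $c$, and $Q(P,P)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), integrate $\del\db(\xi\wedge\bar\xi)=\db\xi\wedge\overline{\db\xi}-\del\xi\wedge\overline{\del\xi}$ against $\omega$. This gives (b) for 1-forms. For a holomorphic 2-form $u$, the form $i\,du\wedge d\bar u$ is nonnegative and exact.

The operator $f\mapsto\del\db f\wedge S$ on sections of $V$ has index zero, and its kernel consists of the parallel sections. Under the hypotheses of (c) we can therefore make $P+\del\db f$ primitive, and then $Q(P,P)=-\|P+\del\db f\|^2$. Part (d) follows from (a) and (c). For (e), choose $c$ with $\deg(P-cR_w)=0$ and apply (c), using $Q(R_w,R_w)=0$.
\end{proof}

Let $G=\Aut^0(X)$ and let $\g$ be the space of holomorphic vector fields. By (b) we have $i_{[Z,W]}\Phi=d\,i_Zi_W\Phi=0$ for $Z,W\in\g$, so $G$ is abelian.

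A {\it twisted field} is a holomorphic vector field $W$ with values in a flat bundle, possibly the trivial one. A current is {\it horizontal} if it is annihilated by $i_W$ and $i_{\bar W}$ for every twisted field. A positive $(1,1)$-current which vanishes on all closed $(2,2)$-forms is horizontal, as one sees by testing it against $i_W\Phi\wedge\overline{i_W\Phi}$.

\begin{definition}
A form $\xi\in\Omega^{1,0}$ is {\it essential} if $\del\db\xi=0$ and $\deg\db\xi\ne0$.
\end{definition}

\begin{theo}\label{RT}
{\em (Ren--Tang \cite{RT})} Let $(X,\omega)$ be a compact SKT threefold which is not K\"ahler.
\begin{enumerate}
\item $\omega$ is not the $(1,1)$-part of a closed real 2-form.
\item There is an essential form.
\item Let $\gamma$ be a closed real $(1,1)$-form with trivial Aeppli class, $Q(\gamma,\gamma)\ge0$ and $\deg\gamma>0$. Then the Bott--Chern class of $\gamma$ contains a positive current.
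\end{enumerate}
\end{theo}

\begin{remark}
These are Corollary 1.3, Theorem 7.1 and Proposition 4.1 of \cite{RT}. The second is stated there as $h^{0,1}_A=h^{0,1}_{BC}+1$. The third is phrased as the existence of one such class, but the construction starts from an arbitrary class with the listed properties; see Step 1 in \cite[\S1.3]{RT}.
\end{remark}

\begin{prop}\label{xi0}
Let $\xi$ be essential and $\sigma=\del\xi$. There is a function $\phi\in W^{1,1}$ such that $\xi_0=\xi+\del\phi$ has the following properties.
\begin{enumerate}
\item $\db\xi_0$ is a complex linear combination of horizontal closed positive currents $T_a$, each Bott--Chern cohomologous to $\Re(t_a\db\xi)$ for some $t_a\in\C$.
\item $\xi_0(W)$ is parallel for every twisted field $W$. For $Z\in\g$ it is the constant $\int\xi(Z)\mu$.
\item $i_Z\sigma=0$ for all $Z\in\g$, and $\xi_0$ is $G$-invariant.
\end{enumerate}
\end{prop}
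\begin{proof}
Put $F=\db\xi$. The forms $\Re(tF)$ are closed and have trivial Aeppli class. Their Bott--Chern classes form a real vector space $E$ of dimension one or two, on which $\deg$ is not zero. By Lemma \ref{index}(a),
$$Q(\Re tF,\Re tF)+Q(\Im tF,\Im tF)\ge0 .$$
If $\dim E=1$, then $Q\ge0$ on $E$. If $\dim E=2$, choose $t\neq0$ with $\deg\Im tF=0$. The second term is then negative, so the first is positive, and $Q>0$ on a nonempty open subset of $E$. In both cases $E$ is spanned by classes to which Theorem \ref{RT}(3) applies. This gives (1), with $\phi$ a linear combination of quasi-plurisubharmonic functions.

Next, $\db(\xi_0(W))=-i_W\db\xi_0=0$ and $\int(Z\phi)\mu=0$, which gives (2).

The form $\sigma$ is holomorphic, so $T_a\wedge\sigma\wedge\bar\sigma=0$. Contracting with $Z$ and $\bar Z$ gives $T_a\wedge R_w=0$ for $w=i_Z\sigma$, and hence $Q(F,R_w)=0$. If $w\ne0$, parts (e) and (a) of Lemma \ref{index} give $\sigma=0$, which is absurd. So $i_Z\sigma=0$. Now $\Lie_Z\xi_0=\Lie_{\bar Z}\xi_0=0$ by Cartan's formula.
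\end{proof}

\section{Twisted forms and holomorphic vector fields}\label{sec:hodge}

In this section we recall the part of the Hodge theory of \cite{Ca} that we need, with flat coefficients, and use it to show that $\g\ne0$.

On forms with values in a flat bundle $V$, let $D=d+i\,\del\omega\wedge$. Then $D^2=0$. Write $\phi^t=(-1)^{k(k-1)/2}\phi$ in degree $k$, and define a Hermitian pairing by
$$(\phi,\psi)\,\frac{\omega^3}{6}=-i\,\big[\phi^t\wedge\bar\psi\wedge e^{-i\omega}\big]_{top}.$$
For $\phi$ of degree $k$ one has
$$\big((D\phi)^t\wedge\bar\psi+\phi^t\wedge\overline{D\psi}\big)\wedge e^{-i\omega}=(-1)^kd\big(\phi^t\wedge\bar\psi\wedge e^{-i\omega}\big),$$
so $D$ is skew-adjoint for the integrated pairing.

At a point write $\omega=i\sum e_j\wedge\bar e_j$. The products $\epsilon_1\wedge\epsilon_2\wedge\epsilon_3$ with
$$\epsilon_j\in\{1,\ e_j,\ \bar e_j,\ 1+e_j\wedge\bar e_j\}$$
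form an orthogonal basis of the exterior algebra. Such a product has square $(-1)^q$, where $q$ is the number of factors of the last two kinds. Those with $q=0$ span $U^0=\Lambda^{\bullet,0}$, and those with $q\le1$ span $U^1=\Lambda^{\bullet,0}\oplus\Lambda^{\bullet,1}$. Hence the pairing is positive definite on $U^0$ and negative definite on the orthogonal complement of $U^0$ in $U^1$.

Let $\Pi$ be the orthogonal projection to $U^0$ and put $\Dir=\Pi D$ on $\Omega^{\bullet,0}(V)$. The basis above shows that $\Dir$ has the symbol of $\del-\del^*$. So $\Dir$ is elliptic and skew-adjoint. Its index from even to odd forms is $\chi(X,V^{-1})=c_1c_2/24=0$. Writing $\HH(V)=\ker\Dir$, we get
\begin{equation}\label{evenodd}
\dim\HH^{ev}(V)=\dim\HH^{odd}(V).
\end{equation}

\begin{lem}\label{HR}
The space $\HH(V)$ consists of the $D$-closed elements of $\Omega^{\bullet,0}(V)$. If $\psi$ is a $D$-closed section of $U^1\otimes V$ which is orthogonal to $\HH(V)$ and has $\int(\psi,\psi)=0$, then $\psi\in D\,\Omega^{\bullet,0}(V)$.
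\end{lem}
\begin{proof}
For $\phi\in\Omega^{\bullet,0}(V)$, the form $D\phi$ lies in $U^1$ and $\int(D\phi,D\phi)=0$. If $\Pi D\phi=0$, definiteness gives $D\phi=0$. For the second claim, solve $\Dir\phi=\Pi\psi$. Then $\psi-D\phi$ is pointwise orthogonal to $U^0$ and its integrated square is zero, so it vanishes.
\end{proof}

\begin{prop}\label{field}
$\HH^{ev}(V)$ is the space of holomorphic $V$-valued 2-forms, and $\g\ne0$.
\end{prop}
\begin{proof}
The equation $D(\phi_0+\phi_2)=0$ says that $\phi_0$ is parallel and $d\phi_2=-i\phi_0\del\omega$. If $\phi_0\ne0$, then $\omega+2\Re(\phi_2/i\phi_0)$ is closed, contrary to Theorem \ref{RT}(1). Together with Lemma \ref{index}(b), this proves the first claim. Since $\Phi\in\HH^{odd}(K^{-1})$, equation \eqref{evenodd} shows that $\HH^{ev}(K^{-1})=\{i_Z\Phi:Z\in\g\}$ is not zero.
\end{proof}

\section{Growth along a flow}\label{sec:flows}

Fix $Z\in\g$ with flow $\varphi_s$, $s\in\C$, and write $a_s=\varphi_s^*a$. Define the $(1,0)$-form $\zeta$ by $i_{\bar Z}\omega=-i\zeta$, and put $\nu=\zeta(Z)=|Z|^2$. Contracting $\del\db\omega=0$ with $Z$ and $\bar Z$ gives
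\begin{equation}\label{laplace}
\Lie_Z\Lie_{\bar Z}\,\omega=2\Re(-i\db\Lie_Z\zeta)-i\del\db\nu .
\end{equation}
Indeed, where $Z=\del/\del z_1$, this is the equation $g_{j\bar k,1\bar1}=g_{j\bar1,1\bar k}+g_{1\bar k,j\bar1}-g_{1\bar1,j\bar k}$. The same identity holds for any real $\del\db$-closed $(1,1)$-current in place of $\omega$.

The function $k(s)=\deg\omega_s$ is comparable to $\|d\varphi_s\|^2_{L^2}$. So a smooth 1-form $a$ satisfies $\|a_s\|_{L^2}^2\le Ck(s)$. Contraction with $\Phi$ identifies $(2,0)$-forms with vectors, and $\varphi_s$ preserves $\mu$. Hence a smooth $(2,0)$-form satisfies $\|a_s\|^2_{L^2}\le Ck(-s)$. In particular,
\begin{equation}\label{torsion}
\|\del\omega_s\|_{L^1}\le C\sqrt{k(s)k(-s)} .
\end{equation}

\begin{lem}\label{growth}
The mean $\bar k(r)$ of $k$ on the circle $|s|=r$ is at most $C(1+r)^2$. If $S'$ is a real $(2,2)$-form with $\db S'=i_W\mu$ for some $W\in\g$, for example a closed form, then
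$$\sum_{\lambda^4=1}\int\omega_{\lambda s}\wedge S'$$
is independent of $s$.
\end{lem}
\begin{proof}
For any real $\del\db$-closed $S'$, equation \eqref{laplace} gives
$$\del_s\del_{\bar s}\int\omega_s\wedge S'=2\Re\,\del_s\Big(-i\int\zeta_s\wedge\db S'\Big).$$
Taking $S'=S$ and integrating over a disc, we find $\bar k'\le C\bar k^{1/2}$. This proves the bound. If $\db S'=i_W\mu$, the integral on the right is $\int\zeta_s(W)\mu$, which is constant. So $\int\omega_s\wedge S'$ is harmonic. By the bound it is a harmonic polynomial of degree at most two, and the claim follows.
\end{proof}

\section{Essential forms and vector fields}\label{sec:pairing}

This section is devoted to the following result.

\begin{prop}\label{pairing}
For every essential form $\xi$ there is $Z\in\g$ with $\int\xi(Z)\mu\ne0$.
\end{prop}

We suppose that all these integrals vanish and reach a contradiction. The argument depends on whether $\sigma=\del\xi$ is zero.

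\subsection{The case $\sigma=0$}

Put $\alpha=\bar\xi$, so that $\db\alpha=0$. The form $\Phi\wedge\alpha$ is $D$-closed and has square zero. By our assumption and Proposition \ref{field}, it is orthogonal to $\HH(K^{-1})$. Lemma \ref{HR} gives
\begin{equation}\label{exact}
\Phi\wedge\alpha=i\,\del\omega\wedge w+\db w_3,
\end{equation}
where $w$ is a holomorphic $K^{-1}$-valued 1-form and $w_3$ has type $(3,0)$. Here $w\ne0$, because $\alpha$ is not $\db$-exact.

Wedge \eqref{exact} with $\alpha\wedge\bar w$ and integrate by parts. The result is $Q(\del\alpha,R_w)=0$. By Lemma \ref{index}(e), after adding a $\del$-exact form to $\xi$ we may assume that
\begin{equation}\label{dxi}
d\xi=c\,w\wedge\bar w,\qquad c\ne0 .
\end{equation}
Now $w\wedge\bar w$ is $\db$-exact. Wedging \eqref{exact} with $\bar w$ therefore shows that $\alpha\wedge\bar w$ is $\db$-exact. So $\xi\wedge w=\del\eta$ for some $\eta\in\Omega^{1,0}(K^{-1})$, and $\del\db\eta=0$ by \eqref{dxi}. If $K$ is trivial, subtract a multiple of $\xi$ from $\eta$ to make $\deg\db\eta=0$. Lemma \ref{index}(d) then gives
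\begin{equation}\label{parallel}
\xi\wedge w=0 .
\end{equation}

It remains to see that \eqref{dxi} and \eqref{parallel} are incompatible. In a local parallel unit frame write $w=dz$, with $z$ a holomorphic function. Then
$$\xi=(p-c\bar z)\,dz,$$
where $p$ is meromorphic and $p\,dz$ is a closed holomorphic form. Suppose first that none of the local functions $p$ has a pole. Then $|p-c\bar z|^2$ is a smooth function on $X$, and $i\del\db|p-c\bar z|^2\ge|c|^2R_w$. Taking degrees gives a contradiction.

So some $p$ has a pole. The derivatives $m=dp/dz$ and $m'=dm/dz$ are global meromorphic sections of $K^2$ and $K^3$, and $m\neq0$. Hence $J=m'^2/m^3$ is a meromorphic function on $X$ with $dJ\wedge w=0$. If $J$ were constant, then $p$ would be an affine function of $z$ or of $(z-z_0)^{-1}$. Since $p\,dz$ is holomorphic, $p$ would have no pole in either case.

Thus $J$ is not constant. After a modification of $X$ and Stein factorization, it gives a map with connected fibres onto a compact curve $\Sigma$. The forms $\xi$ and $d\xi$ are annihilated by vectors tangent to the general fibre, so they descend to the complement of a finite subset of $\Sigma$. A multiple of a small circle around a puncture lifts to the boundary of a small disc, on which $\xi$ is smooth. The boundary terms in Stokes' theorem therefore tend to zero, and $\int_\Sigma d\xi=0$. This contradicts \eqref{dxi}.

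\subsection{The case $\sigma\ne0$}

Fix $0\ne Z\in\g$ and use the notation of Section \ref{sec:flows}. The form
$$\kappa=i_Z\del\zeta=\Lie_Z\zeta-\del\nu$$
plays the role of the mean curvature of the orbits. We will show that its ergodic average vanishes. The main point is \eqref{alvarez} below, a measurable counterpart of the theorem that the basic mean curvature of a Riemannian foliation is closed \cite{AL}.

No $\del$-closed $(1,0)$-form is essential, since otherwise we could subtract a multiple of it from $\xi$ and get $\sigma=0$ from Lemma \ref{index}(d). So $\db S$ pairs to zero with all such forms, and by Serre duality it is $\del$-exact. Hence
\begin{equation}\label{sG}
\Big|\int\theta\wedge\db S\Big|\le C\|\del\theta\|_{L^1}
\end{equation}
for every integrable $(1,0)$-form $\theta$ with $\del\theta$ integrable.

\medskip\noindent{\it Averages.} Let $\chi$ be a nondecreasing smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For large $N$ consider the probability density
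$$\rho_N(s)=c_N\,\chi(|s|)\big(1-\chi(|s|/N)\big)|s|^{-2},\qquad c_N=O(1/\log N),$$
and put $\av{a}=\int_\C\rho_N(s)\,a_s$. These densities are even and asymptotically translation invariant. By the mean ergodic theorem, on functions and $(3,0)$-forms the averages converge in $L^2$ to the projection $\E$ onto the invariant elements. On integrable forms of top degree they converge in $L^1$. Put
$$v_N=\av{\nu},\qquad b_N=\av{\Lie_Z\zeta},\qquad\Theta_N=\av{\Lie_Z\Lie_{\bar Z}\omega},\qquad\kappa_N=\av\kappa=b_N-\del v_N .$$
Integrating by parts in $s$ and using Lemma \ref{growth}, we get
$$b_N=\int\rho_N\frac{\zeta_s}{s}+O(c_N)\ \text{ in }L^2,\qquad\Theta_N=\int\rho_N\frac{\omega_s}{|s|^2}+O(c_N)\ \text{ in }L^1 .$$
In the same way, $b_N$ and $\del b_N=\av{\Lie_Z\del\zeta}$ are bounded in $L^2$, while $\Lie_Zb_N$ and $\Lie_{\bar Z}b_N$ are $O(c_N)$ in $L^2$.

Let $\varepsilon>0$, $y=v_N+\varepsilon$ and $\theta=\kappa_N/y$. Since $i\zeta_s\wedge\bar\zeta_s\le\nu_s\,\omega_s$, the Cauchy--Schwarz inequality gives $ib_N\wedge\bar b_N\le y\,\Theta_N+o(1)$. Here $o(1)$ tends to zero in $L^1$ as $N\to\infty$ with $\varepsilon$ fixed. Averaging \eqref{laplace} and dividing by $y$, we obtain
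\begin{align*}
P:=2\Re(-i\db\theta)+i\del\db\log y&=\frac{\Theta_N}{y}-\frac{ib_N\wedge\bar b_N}{y^2}+i\theta\wedge\bar\theta\\
&\ge i\theta\wedge\bar\theta-o(1).
\end{align*}
Write $\|\theta\|^2=\int i\theta\wedge\bar\theta\wedge S$. Taking degrees gives
\begin{equation}\label{theta}
\|\theta\|^2-o(1)\le\deg P=2\Re\Big(-i\int\theta\wedge\db S\Big).
\end{equation}
So for large $N$, both $\|\theta\|$ and $\deg P$ are bounded independently of $\varepsilon$. In particular $\del v_N$ is bounded in $L^2$.

Now put $q=\varepsilon/y\in(0,1]$. From $\int\del\db q\wedge S=0$ and an integration by parts,
$$\|q^{1/2}\del\log y\|^2=\int q\,i\del\db\log y\wedge S\le C+C\|\theta\|\big(1+\|q^{1/2}\del\log y\|\big).$$
Hence $\|q^{-1/2}\del q\|$ is also bounded independently of $\varepsilon$.

\medskip\noindent{\it The limit.} Along a subsequence, $v_N\to v=\E\nu$ in $L^2$ and weakly in $W^{1,2}$, while $b_N\to b$ and $\del b_N\to\del b$ weakly in $L^2$. The function $v$ is bounded, and positive almost everywhere because $\nu$ is. The form $b$ is invariant under the flow and $b(Z)=\E(Z\nu)=0$, so $i_Z\del b=0$. Put $\kappa_\infty=b-\del v$. We claim that
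\begin{equation}\label{alvarez}
v\,\del b=\del v\wedge b .
\end{equation}
Since $\E\Lie_Z=0$ and $\E\varphi_s^*=\E$, we have
$$\E\big(\zeta\wedge(\Lie_Z\del\zeta)_s\big)=-\E\big((\Lie_Z\zeta)_{-s}\wedge\del\zeta\big).$$
Integrating against $\rho_N$ and passing to the limit gives $\E(\zeta\wedge\del b)=-\E(b\wedge\del\zeta)$. Now contract with $Z$. By the invariance of $b$, the left side becomes $\lim v_N\del b=v\,\del b$. The right side becomes $\lim b\wedge\kappa_N=b\wedge\kappa_\infty=\del v\wedge b$. This proves \eqref{alvarez}.

Let $\theta_\varepsilon=\kappa_\infty/(v+\varepsilon)$ and $q_\varepsilon=\varepsilon/(v+\varepsilon)$. The bounds above pass to the weak limit, so $\theta_0=\kappa_\infty/v$ lies in $L^2$. By \eqref{alvarez},
$$\del\theta_\varepsilon=\del\Big(\frac b{v+\varepsilon}\Big)=\frac{\varepsilon\,\del b}{(v+\varepsilon)^2}=-\del q_\varepsilon\wedge\theta_0 .$$
Combining this with \eqref{theta} and \eqref{sG}, we get
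$$\|\theta_\varepsilon\|^2\le C\|\del\theta_\varepsilon\|_{L^1}\le C\|q_\varepsilon^{1/2}\theta_0\| .$$
The right side tends to zero with $\varepsilon$, by dominated convergence. Therefore $\kappa_\infty=0$.

\medskip\noindent{\it Conclusion.} Let $\xi_0$ be as in Proposition \ref{xi0}, and consider the integrable top form $M=\xi_0\wedge\bar\sigma\wedge\del\omega$. By Stokes' theorem,
$$\int M=\int\sigma\wedge\bar\sigma\wedge\omega>0 .$$
Our assumption says that $\xi_0(Z)=0$. So the invariant form $\xi_0\wedge\bar\sigma$ is annihilated by $i_Z$ and $i_{\bar Z}$. Since $i_Zi_{\bar Z}\del\omega=i\kappa$, it follows that
$$i_Zi_{\bar Z}\av M=i\,\xi_0\wedge\bar\sigma\wedge\kappa_N .$$
The right side tends weakly to zero on every set where $\xi_0$ is bounded. Hence the $L^1$ limit of $\av M$ is zero. But $\int\av M=\int M>0$. This contradiction completes the proof of Proposition \ref{pairing}. \qed

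\begin{cor}\label{Sprime}
There are $W\in\g$ and $\tau\in\Omega^{1,2}$ such that $S'=S+\del\tau+\db\bar\tau$ satisfies $\db S'=i_W\mu$.
\end{cor}
\begin{proof}
The closed $(2,3)$-forms $\db S$ and $i_W\mu$ define the functionals $\deg\db\xi$ and $\int\xi(W)\mu$ on the Aeppli group $H^{1,0}_A$. By Proposition \ref{pairing}, the first vanishes on the common kernel of the others, so it is one of them. The duality between Aeppli and Bott--Chern cohomology gives $\db S=i_W\mu+\del\db\tau$.
\end{proof}

\section{Compactness of the automorphism group}\label{sec:compact}

Fix an essential form $\xi$, and let $\xi_0$ and $T_a$ be as in Proposition \ref{xi0}.

\begin{prop}\label{bounded}
If $Z\in\g$ and $\xi_0(Z)=1$, then $k$ is bounded on $\C$.
\end{prop}
\begin{proof}
Suppose not, and choose $s_j$ with $h_j=\sum_{\lambda^4=1}k(\lambda s_j)\to\infty$. Along a subsequence, $\omega_{\lambda s_j}/h_j$ converges to a positive $\del\db$-closed current $\Theta_\lambda$. The sum $\Theta=\sum\Theta_\lambda$ has degree one. By Lemma \ref{growth} it vanishes on closed $(2,2)$-forms and on the form $S'$ of Corollary \ref{Sprime}. We will show that $\Theta$ is closed. Then $1=\int\Theta\wedge S=\int\Theta\wedge S'=0$, which is absurd.

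The current $\Theta$ is horizontal, hence so is each $\Theta_\lambda$. A twisted field $W$ lifts to a complete vector field on the universal cover, where \eqref{laplace} gives $\Lie_W\Lie_{\bar W}\Theta_\lambda=0$. Pairing the translates of $\Theta_\lambda$ with a positive test form, we obtain a nonnegative harmonic function on $\C$, which must be constant. So $\Theta_\lambda$ is invariant under $W$, and
\begin{equation}\label{basic}
i_W\del\Theta_\lambda=0\qquad\text{for every twisted field }W.
\end{equation}

\medskip\noindent{\it First case: some holomorphic 2-form does not lie in $i_ZH^0(K)$.} Write this form as $i_W\Phi$, with $W$ twisted by $K$. If $Z\wedge W$ vanished identically, we would have $W=\xi_0(W)Z$ with $\xi_0(W)\in H^0(K)$, which is excluded. So the zero set $A$ of $Z\wedge W$ is a proper analytic subset. By \eqref{basic}, the $(2,1)$-current $\del\Theta$ vanishes outside $A$.

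By the Skoda--El Mir theorem \cite[III.2]{De}, $\mathbf 1_{X\setminus A}\Theta$ is closed. The remainder $\mathbf 1_A\Theta$ is a positive $\del\db$-closed $(1,1)$-current supported on $A$. Such a current is a combination, with constant coefficients, of the currents of integration on the surfaces contained in $A$ \cite{AB}. So $\Theta$ is closed.

\medskip\noindent{\it Second case: every holomorphic 2-form lies in $i_ZH^0(K)$.} We first lift the flow to the Courant algebroid. For trivial coefficients, \eqref{evenodd} now gives $\HH^{odd}=H^0(K)$. The exact $(2,1)$-form $\Lie_Z\del\omega$ is $D$-closed, has integrated square zero, and is orthogonal to $H^0(K)$ by type. By Lemma \ref{HR}, its Dolbeault class is $c[\del\omega]$ for a constant $c$. Also, $\Lie_{\bar Z}\del\omega$ is $\db$-exact. Hence $[\del\omega_s]=e^{cs}[\del\omega]$, and the growth bound of Lemma \ref{growth} forces this class to be constant.

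With $\Gamma$ the Green operator of $\db$, the $(2,0)$-forms $\beta(s)=\db^*\Gamma(\del\omega_s-\del\omega)$ therefore satisfy
$$\db\beta(s)=\del\omega_s-\del\omega .$$
The operator $\db^*\Gamma$ has order $-1$, so it is compact on $L^1$. By \eqref{torsion}, along a further subsequence $\beta(\lambda s_j)/h_j\to\beta_\lambda$ in $L^1$, and $\db\beta_\lambda=\del\Theta_\lambda$. Consider the measurable $(3,0)$-forms
$$g(s)=\xi_0\wedge\beta(s),\qquad g_\lambda=\xi_0\wedge\beta_\lambda .$$
Then $g(\lambda s_j)/h_j\to g_\lambda$ in measure. Note that every $\Omega\in H^0(K)$ is invariant and satisfies $\xi_0\wedge i_Z\Omega=\Omega$.

Since $\Theta_\lambda$ is invariant, $\varphi_t^*\beta_\lambda-\beta_\lambda$ is holomorphic. So there is $\Omega\in H^0(K)$ with $\varphi_{mt}^*g_\lambda=g_\lambda+m\Omega$ for all integers $m$. The functions $|\varphi_{mt}^*g_\lambda|$ all have the same distribution with respect to $\mu$, so $\Omega=0$. Thus $g_\lambda$ is invariant.

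The form $\beta(s)+\varphi_s^*\beta(-s)$ is also holomorphic, so
$$g(s)+\varphi_s^*g(-s)\in H^0(K).$$
Put $s=\lambda s_j$ and divide by $h_j$. As the flow preserves both $\mu$ and $g_{-\lambda}$, the second term converges in measure to $g_{-\lambda}$. Hence $g_\lambda+g_{-\lambda}\in H^0(K)$. Subtracting a holomorphic form from $\sum\beta_\lambda$, we obtain $\beta$ with
$$\db\beta=\del\Theta,\qquad\xi_0\wedge\beta=0 .$$
Contraction with $Z$ gives $\beta=\xi_0\wedge w$, where $w=i_Z\beta$ is holomorphic by \eqref{basic}. So $\del\Theta=\db\xi_0\wedge w$.

Finally, $\Theta$ vanishes on the closed $(2,2)$-form $\bar w\wedge\del\omega$. Hence $\int\del\Theta\wedge\bar w\wedge\omega=0$, that is, $Q(\db\xi,R_w)=0$. Then $\int T_a\wedge R_w\wedge\omega=0$ for each $a$, and positivity gives $T_a\wedge w=0$. So $\del\Theta=0$.
\end{proof}

\begin{lem}\label{proper}
A sequence in $G$ whose graphs have bounded volume has a convergent subsequence.
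\end{lem}
\begin{proof}
By Bishop's theorem, a subsequence of the graphs converges in the Barlet space of 3-cycles on $X\times X$ \cite{Li}. The cycles near the limit have degree one over both factors. Such a cycle is the graph of an automorphism unless one of its projections has a fibre of positive dimension, and this is a closed analytic condition. So if the limit is not a graph, it is the central member of an analytic family of cycles over a disc whose other members are graphs of automorphisms $\psi(t)$.

The logarithmic derivative $W(t)=\psi(t)^{-1}\psi'(t)\in\g$ is holomorphic on the punctured disc. The total space of the family is analytic and proper over the disc. So the integral of $p_1^*\omega\wedge p_2^*\mu$ over the part above a smaller disc is finite. Up to a constant, this integral is
$$\int\Big(\int_X|W(t)|^2\mu\Big)\,i\,dt\wedge d\bar t .$$
Thus $W(t)$ is square integrable and extends across $t=0$. Then $\psi(t)$ converges in $\Aut(X)$, and the limit cycle is a graph after all. The subsequence converges uniformly to the corresponding automorphism, which lies in $G$.
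\end{proof}

\begin{theo}\label{compact}
$G$ is a compact complex torus of positive dimension.
\end{theo}
\begin{proof}
The graph of $\varphi_s$ has volume proportional to
$$\int(\omega+\omega_s)^3=2\int\omega^3+3\int(\omega_s+\omega_{-s})\wedge\omega^2 .$$
So $\exp(\C Z)$ is relatively compact whenever $\xi_0(Z)=1$. By Proposition \ref{pairing} such fields exist, and therefore they span $\g$. Since $G$ is connected and abelian, it is compact.
\end{proof}

\section{The classification}\label{sec:class}

A compact complex torus $G$ which acts effectively on a compact connected complex manifold $X$ has finite stabilizers, since a connected compact complex group has no nontrivial holomorphic representations. The quotient is then a complex orbifold, and we call $X\to X/G$ a {\it Seifert $G$-bundle}.

\begin{theo}\label{main}
Let $X$ be a compact connected SKT threefold with $c_1^{BC}(X)=0$ which is not K\"ahler. Then $G=\Aut^0(X)$ is a compact complex torus of dimension one or two, and $X$ is a Seifert $G$-bundle over a K\"ahler orbifold $Y$ with flat canonical bundle.
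\end{theo}
\begin{proof}
By Theorem \ref{compact}, $G$ is a nontrivial torus. Its dimension is not three, as $X$ is not a torus. The canonical bundle of $X$ is the pullback of that of $Y=X/G$, and the flat metric descends. It remains to show that $Y$ is K\"ahler when it is a surface.

Let $a$ be the pullback of a closed real 1-form on $Y$. Then $a^{1,0}$ is $\del$-closed and annihilates $\g$, so it is not essential by Proposition \ref{pairing}. Hence $a^{1,0}=w+\del f$ with $w$ holomorphic. Averaging over $G$, we may assume that $f$ and $w$ come from $Y$. Since $da=0$, the function $\Im f$ is pluriharmonic, hence constant, and so $[a]=[2\Re w]$. Thus $\Re:H^0(Y,\Omega^1)\to H^1(Y,\R)$ is onto. It is injective by the maximum principle, so $b_1(Y)$ is even.

A resolution of the normal surface underlying $Y$ has the same $b_1$, so it is K\"ahler \cite{Bu,La}. A compact normal surface with rational singularities and a K\"ahler resolution is a K\"ahler space \cite{Fu83}. To get an orbifold metric, add a small multiple of $i\del\db\sum\chi_a|z_a|^2$, where the $z_a$ are uniformizing coordinates and the $\chi_a$ form a partition of unity on that space.
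\end{proof}

Let $X\to Y$ be a Seifert bundle over a K\"ahler orbifold whose fibre is an elliptic curve generated by $Z$. Choose an invariant $(1,0)$-form $\xi$ with $\xi(Z)=1$. Then $d\xi$ comes from $Y$, and we call its class $c=c^{2,0}+c^{1,1}\in H^2(Y,\C)$ the {\it Chern class} of the bundle. By a {\it K3 orbifold} we mean a surface with singularities of type $A_m$ at worst whose minimal resolution is a K3 surface.

\begin{theo}\label{list}
A compact connected complex threefold with trivial canonical bundle has an SKT metric if and only if it is one of the following:
\begin{enumerate}
\item a K\"ahler manifold;
\item a principal bundle over an elliptic curve whose fibre is a complex 2-torus;
\item a Seifert elliptic bundle over a complex 2-torus or a K3 orbifold $Y$, whose Chern class satisfies
\begin{equation}\label{anomaly}
\int_Yc^{1,1}\wedge\overline{c^{1,1}}=\int_Yc^{2,0}\wedge\overline{c^{2,0}} .
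\end{equation}
\end{enumerate}
\end{theo}
\begin{proof}
Suppose that $X$ is SKT and not K\"ahler, and apply Theorem \ref{main}. Contracting a holomorphic volume form with a basis of $\g$ gives a holomorphic volume form on the orbifold $Y$. So the stabilizers act faithfully and with determinant one on the normal spaces to the orbits. If $\dim Y=1$, they are trivial and $Y$ is an elliptic curve. If $\dim Y=2$, they are abelian subgroups of $SU(2)$, so the singularities are of type $A_m$. The minimal resolution is then K\"ahler with trivial canonical bundle, and $Y$ is a torus or a K3 orbifold.

Now take any Seifert elliptic bundle over such a surface. By Hodge theory on $Y$ we may choose $\xi$ so that $\sigma=\del\xi$ and $F=\db\xi$ are both closed. Then
$$\del\db(\xi\wedge\bar\xi)=F\wedge\bar F-\sigma\wedge\bar\sigma .$$
If $\omega$ is SKT, its integral along the fibres is pluriharmonic on $Y$, hence a positive constant. Integrating the identity against $\omega$ gives \eqref{anomaly}. Conversely, if \eqref{anomaly} holds and $\omega_Y$ is a K\"ahler form, we can solve $i\del\db f\wedge\omega_Y=F\wedge\bar F-\sigma\wedge\bar\sigma$ with $f>0$. Then $i\xi\wedge\bar\xi+f\omega_Y$ is SKT.

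In case (2), let $\xi_1,\xi_2$ be the components of a connection form of type $(1,0)$. Then $i\sum\xi_j\wedge\bar\xi_j+\omega_Y$ is SKT, because $Y$ is a curve.
\end{proof}

\begin{cor}
A compact non-K\"ahler SKT threefold with trivial canonical bundle has Euler characteristic zero. If $b_1=0$, then $1\le b_2\le20$ and $b_3=2b_2+2$. In particular, no complex structure with trivial canonical bundle on a connected sum of copies of $S^3\times S^3$ is SKT.
\end{cor}
\begin{proof}
The torus action is locally free, so $\chi=0$. If $b_1=0$, then $Y$ is a K3 orbifold, so $3\le b_2(Y)\le22$. The Leray spectral sequence gives $b_2(X)=b_2(Y)-2$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}[Bundles over K3 surfaces]
Let $Y$ be a K3 surface whose Picard lattice contains classes $c_1,c_2$ with $c_1^2=c_2^2=0$ and $c_1c_2=1$. The principal bundle with fibre $\C/(\mathbb Z+i\mathbb Z)$ and Chern class $c_1+ic_2$ satisfies \eqref{anomaly}. It is simply connected and has $b_2=20$, so the upper bound in the corollary is attained.
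\end{example}

\begin{example}[Nilmanifolds]
The SKT nilmanifolds of \cite{FPS} are torus bundles over tori. They include examples with $c^{2,0}=0$ and examples with $c^{2,0}\ne0$, so both kinds of essential form considered in Section \ref{sec:pairing} occur.
\end{example}

\begin{example}[Dimension four]
Let $N$ be a nilmanifold with invariant $(1,0)$-forms satisfying
$$de_1=de_2=0,\qquad de_3=e_1\wedge\bar e_2,\qquad de_4=e_1\wedge\bar e_1+\tfrac12e_2\wedge\bar e_2 .$$
Since $\sum de_j\wedge d\bar e_j=0$, the metric $i\sum e_j\wedge\bar e_j$ is SKT. Choose the lattice to be invariant under the automorphism $\iota$ which changes the signs of $e_1$ and $e_3$. Then $N/\iota$ is an SKT orbifold with transverse $A_1$ singularities along surfaces. Its blow-up $X$ along these surfaces is smooth, has trivial canonical bundle, and is SKT by \cite{FT}. We claim that no finite cover $X'$ of $X$ is a Seifert torus bundle over a K\"ahler orbifold.

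The cover $X'$ induces a finite cover $N'$ of $N$ and a generically finite meromorphic map $N'\dashrightarrow X'$. By Hartogs' theorem, a holomorphic vector field on $X'$ lifts to a field $\sum f_jZ_j$ on $N'$, where the $Z_j$ are dual to the $e_j$. The functions $f_1,f_2$ are holomorphic, hence constant, and
$$\db f_3=-f_1\bar e_2,\qquad\db f_4=-f_1\bar e_1-\tfrac12f_2\bar e_2 .$$
So $f_3$ and $f_4$ are pluriharmonic, hence constant, and $f_1=f_2=0$. Invariance under $\iota$ near a fixed surface gives $f_3=0$.

A complex torus acting effectively on $X'$ is therefore trivial or generated by $Z_4$. If the quotient were K\"ahler, then $N'$ or $N'/\exp(\C Z_4)$ would be bimeromorphic to a K\"ahler manifold. But on both of these the form $e_1\wedge\bar e_2$ violates the $\del\db$-lemma. So Theorem \ref{main} fails in dimension four. Related SKT manifolds of higher dimension appear in \cite{AKV}.
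\end{example}

\end{document}
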